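\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cD}{\mathcal D}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Bx}{Box}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\hol}{hol}

\begin{document}

\title[Slow entropy of horocycle and earthquake flows]{Slow Entropy of the Teichm\"uller Horocycle Flow and the Earthquake Flow}
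\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the orbit complexity of the horocycle flow on strata of translation surfaces, for every ergodic $\SL_2(\R)$-invariant probability measure. Suppose that the measure has rank $r$ and $k$ relative directions, and let $\lambda$ be the second Lyapunov exponent of the Kontsevich--Zorich cocycle on its tangent space. Then:
\begin{enumerate}
\item Ratner's invariant of Kakutani equivalence equals $k+(2r-2)(1+\lambda)$.
\item The polynomial slow entropy equals $3+k+(2r-2)(1+\lambda)$.
\end{enumerate}
The remaining Lyapunov exponents play no role. In particular Thurston's earthquake flow in genus $g$ has slow entropy $3+(6g-8)(1+\lambda)$, and the horocycle flow on $\mathcal H(2)$ has slow entropy $17/3$. We also compute both invariants for Cartesian products.
\end{abstract}

\maketitle

\section{Introduction}

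Unipotent flows have zero entropy, but the number of their distinguishable orbit segments of length $R$ grows like a power of $R$. The exponent of this power is an invariant, and it is known exactly.

To make this precise, let $T_t$ be a measure preserving flow on a probability space $(X,\mu)$, let $\cP$ be a finite measurable partition, and write $\cP(x)$ for the atom containing $x$. Lebesgue measure on $\R$ is denoted by $|\cdot|$.

\begin{Definition}[cf.\ \cite{Ra81}]
Points $x,x'$ are \textbf{$(\epsilon,\cP,R)$-matchable} if there are sets $A,A'\subset[0,R]$ of measure greater than $(1-\epsilon)R$ and an increasing absolutely continuous bijection $h:A\to A'$ such that
\[
|h'(t)-1|<\epsilon\quad\text{and}\quad \cP(T_tx)=\cP(T_{h(t)}x')\qquad\text{for }t\in A.
\]
The points matchable with a given $x$ form a \textbf{Kakutani ball}. Those for which $h$ can be taken to be the identity form a \textbf{Hamming ball}.
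\end{Definition}

Let $N^{\rm Kak}_R(\epsilon,\cP)$ and $N^{\rm Ham}_R(\epsilon,\cP)$ be the least numbers of balls of the two kinds that cover a set of measure greater than $1-\epsilon$. Set
\begin{align*}
\mathsf s(T)&=\sup_{\cP}\lim_{\epsilon\to0}\liminf_{R\to\infty}\frac{\log N^{\rm Ham}_R(\epsilon,\cP)}{\log R},\\
\mathsf e(T)&=\sup_{\cP}\lim_{\epsilon\to0}\liminf_{R\to\infty}\frac{\log N^{\rm Kak}_R(\epsilon,\cP)}{\log R}.
\end{align*}
The first number is the \textbf{polynomial slow entropy} of Katok and Thouvenot \cite{KT}, an invariant of isomorphism. The second is \textbf{Ratner's invariant} \cite{Ra81}. It is unchanged by integrable time changes, that is, by Kakutani equivalence.

Consider a unipotent flow on a homogeneous space of finite volume, and suppose that the adjoint of its generator has Jordan blocks of sizes $m_i+1$. Kanigowski, Vinhage and Wei \cite{KVW19} showed that $\mathsf s=\frac12\sum m_i(m_i+1)$. For ergodic flows on compact quotients of semisimple groups they also showed that $\mathsf e=\mathsf s-3$ \cite{KVW21}.

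\medskip

In this paper we solve the same problem for the two best known non-homogeneous relatives of unipotent flows. These are the horocycle flow on moduli spaces of translation surfaces and Thurston's earthquake flow. Put
\[
G=\SL_2(\R),\qquad u_t=\begin{pmatrix}1&t\\0&1\end{pmatrix},\qquad a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix}.
\]
By Eskin and Mirzakhani \cite{EM}, an ergodic $G$-invariant probability measure $\mu$ on a stratum of unit area translation surfaces is the natural measure on an affine invariant submanifold $M$. In period coordinates the cone over $M$ is an open subset of $E\otimes\R^2$, where $E\subset H^1(S,\Sigma;\R)$ is a subspace of the cohomology of the surface relative to its singularities. Let $p$ be the projection to absolute cohomology, and put
\[
r=\tfrac12\dim p(E),\qquad k=\dim(E\cap\ker p).
\]
For a component of a stratum, $r$ is the genus and $k+1$ is the number of singularities. The Kontsevich--Zorich cocycle over $a_t$ has on $p(E)$ the Lyapunov exponents $\pm\lambda_1,\dots,\pm\lambda_r$, with $1=\lambda_1\ge\lambda_2\ge\dots\ge0$. We write $\lambda=\lambda_2$, with the convention $\lambda=0$ if $r=1$, and
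\[
\Delta(M)=k+(2r-2)(1+\lambda).
\]

\begin{Theorem}\label{thm:main}
For every affine invariant submanifold $M$, the horocycle flow on $(M,\mu)$ satisfies
\[
\mathsf e(u_t)=\Delta(M),\qquad \mathsf s(u_t)=\Delta(M)+3.
\]
The same values are obtained if $\liminf$ is replaced by $\limsup$ in the definitions.
\end{Theorem}

Ratner introduced her invariant in order to distinguish Cartesian powers of classical horocycle flows. Our proof treats products as well.

\begin{Theorem}\label{thm:product}
Let $M_1,\dots,M_\nu$ be affine invariant submanifolds, at least one of which is not a closed $G$-orbit. The product of their horocycle flows satisfies
\[
\mathsf s=\sum_{i=1}^\nu\bigl(\Delta(M_i)+3\bigr),\qquad \mathsf e=\mathsf s-3,
\]
again with either $\liminf$ or $\limsup$.
\end{Theorem}

As far as we know, neither invariant had been determined on any stratum of genus at least two. Earlier exact computations for parabolic flows include, besides the homogeneous case, Kanigowski's work on smooth flows on surfaces \cite{Ka}. We refer to \cite{KKW} for a survey of slow entropy and to \cite{CW} for a survey of the horocycle flow on strata.

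Mirzakhani \cite{Mi} proved that the earthquake flow on the bundle of unit length measured laminations over $\mathcal M_g$ is measurably isomorphic to the horocycle flow on unit area quadratic differentials. Here both spaces carry their natural Lebesgue class measures. Thus Theorem~\ref{thm:main} has the following consequence.

\begin{Corollary}\label{cor:earthquake}
Let $g\geq 2$, and let $1+\lambda$ be the second largest Lyapunov exponent of the Teichm\"uller geodesic flow $a_t$ on quadratic differentials of genus $g$, the largest being $2$. The earthquake flow in genus $g$ has
\[
\mathsf e=(6g-8)(1+\lambda),\qquad \mathsf s=3+(6g-8)(1+\lambda).
\]
\end{Corollary}

In genus two the exponents are known: Bainbridge \cite{Ba} proved that $\lambda=1/3$ on $\mathcal H(2)$ and $\lambda=1/2$ on $\mathcal H(1,1)$.

\begin{Corollary}\label{cor:genus2}
The horocycle flow has $(\mathsf s,\mathsf e)=(17/3,\,8/3)$ on $\mathcal H(2)$, and $(\mathsf s,\mathsf e)=(7,4)$ on $\mathcal H(1,1)$.
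\end{Corollary}

So, unlike for unipotent flows, the exponents need not be integers. It may also be surprising that only one Lyapunov exponent appears. The reason is that a Hamming ball imposes conditions along a whole family of geodesic rays, and the slow directions of these rays are in general position.

\medskip

The lower bounds rest on the idea behind the Main Lemma of Lindenstrauss and Wei \cite[\S4]{LW23}, \cite{LW25}. In a matching of two orbits, two long stretches of closeness that arise for different reasons are separated by a gap which is larger than their length by a power. Consequently a dense matching consists mostly of stretches of nearly maximal length. This mechanism goes back to Ratner \cite{Ra79} and was extended in \cite{KVW21}. As in \cite{LW25}, the exceptional set is controlled by a Remez-type inequality.

In those works the divergence of nearby orbits is polynomial in time, which allows one to cut a matching into intervals. On strata the divergence is governed by the Kontsevich--Zorich cocycle, and no such decomposition is available. Instead we assign to each matched pair of points a \emph{depth}, measured along the backward geodesic, and prove the gap property one depth at a time (\S\ref{sec:main}).

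The exact exponent then comes from a uniform growth estimate for vectors normal to the $G$-orbits (\S\ref{sec:growth}). It is of the type found by Furstenberg and Kifer \cite{FK} for random matrix products; compare also \cite{CE}. We deduce it from the work of Eskin, Filip and Wright \cite{EFW} by a double ergodicity argument, a device familiar from boundary theory \cite{Kai}.

\section{Some preliminaries}\label{sec:prelim}

Throughout, $\norm g$ is the operator norm of $g\in G$, and $|g-I|$ is the largest absolute value of an entry of $g-I$. The letter $C$ denotes constants that do not depend on the time scales $n,m,j$ or on the points considered.

\subsection{Our setup}
Let $M$ be an affine invariant submanifold. We discard the points at which $M$ crosses itself, or at which an automorphism of the surface acts nontrivially on $E$. These form a closed $G$-invariant null set. What remains is a manifold, on which $E$ is a flat bundle. The flow $a_t$ is mixing, by the Howe--Moore theorem.

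An element $g\in G$ identifies the cohomology of $z$ with that of $gz$. We denote this map, the Kontsevich--Zorich cocycle, by $g_*$. We use the continuous norm of Avila, Gou\"ezel and Yoccoz \cite{AGY},
\[
\norm\xi_z=\sup_\gamma\frac{|\xi(\gamma)|}{|\hol_z(\gamma)|},
\]
where $\gamma$ runs over the saddle connections of $z$. Directly from the definition,
\begin{equation}\label{eq:norm}
\norm g^{-1}\norm\xi_z\le\norm{g_*\xi}_{gz}\le\norm g\norm\xi_z .
\end{equation}

Let $E^{\rm taut}_z\subset E_z$ be the plane spanned by the real and imaginary parts of the periods of $z$. Let $E^\perp_z$ consist of the classes whose image under $p$ is symplectically orthogonal to $p(E_z^{\rm taut})$. The splitting $E=E^{\rm taut}\oplus E^\perp$ is $G$-invariant, and on $E^{\rm taut}$ the cocycle is isomorphic to the standard representation $\R^2$. Put
\[
E^0=E\cap\ker p,\qquad W=E^\perp/E^0,
\]
and give $W$ the quotient norm. These bundles have dimensions $k$ and $2r-2$. The monodromy of $E^0$ is finite, so its Lyapunov exponents vanish. Those of $W$ are $\pm\lambda_2,\dots,\pm\lambda_r$. By Forni \cite{Fo},
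\begin{equation}\label{eq:gap}
\lambda<1 .
\end{equation}

From now on we let
\[
M=M_1\times\dots\times M_\nu,\qquad \nu\ge1,
\]
with the product measure $\mu$, the diagonal action of $G$, and a fixed Riemannian distance $d$. Objects attached to $M_i$ carry the index $i$; in particular $\lambda^{(i)}$ is the exponent $\lambda$ of $M_i$. We assume that $M_1$ is not a closed orbit, so that $\dim E_1\ge3$. We put
\[
\Delta=\sum_i\Delta(M_i)+3(\nu-1),\qquad \kappa=\tfrac12\bigl(1-\max_i\lambda^{(i)}\bigr)>0 .
\]
Our goal is to prove that $\mathsf e=\Delta$ and $\mathsf s=\Delta+3$.

\subsection{The normal bundle}
Define
\[
\cN=\bigoplus_{i=1}^\nu\bigl(E_i^\perp\otimes\R^2\bigr)\ \oplus\ \bigoplus_{i=2}^\nu\mathfrak{sl}_2(\R).
\]
An element $g$ acts by $g_*\otimes g$ on the summands of the first kind, and by conjugation on those of the second. We write elements of $\cN$ as $w=(w_1,\dots,w_\nu,X_2,\dots,X_\nu)$.

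Decompose $w=w^++w^0+w^-$ as follows. The part $w^+$ consists of the real parts of the $w_i$ and the upper right entries of the $X_i$. The part $w^-$ consists of the imaginary parts and the lower left entries, and $w^0$ of the diagonal entries. The norm of $w$ is the maximum of the norms of all these components. We record four properties.

\begin{enumerate}[label=(N\arabic*)]
\item\label{N1} $\norm{gw}\le C\norm g^2\norm w$.
\item\label{N2} As functions of $t$, the quantities $\norm{a_{-t}w^+}$ and $e^{-2t}\norm{a_{-t}w^-}$ are nonincreasing, $\norm{a_{-t}w^-}$ is nondecreasing, and $\norm{a_{-t}w^0}$ is constant.
\item\label{N3} For almost every $z$ and all sufficiently large $t$, every $w\in\cN_z$ satisfies $\norm{a_{-t}w^+}\le e^{-\kappa t}\norm{w^+}$.
\item\label{N4} For $w\ne0$ and $\rho>0$,
\[
\bigl|\{s\in[-1,1]:\norm{(u_sw)^+}\le\rho\norm w\}\bigr|\le C\sqrt\rho .
\]
\end{enumerate}

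The first two follow from \eqref{eq:norm}, and the third from \eqref{eq:gap} and Oseledets' theorem. For the fourth, transport $(u_sw)^+$ back to $z$ by the cocycle. This changes norms by a bounded factor. The result is a vector valued polynomial in $s$ of degree at most two, whose largest coefficient has norm comparable to $\norm w$.

\subsection{Normal coordinates and the matching function}
For $z_i\in M_i$ and $w_i\in E_i^\perp\otimes\R^2$, follow the straight segment $z_i+tw_i$, $0\le t\le1$, in period coordinates. If the segment stays in the cone over $M_i$, let $z_i\oplus w_i$ be its endpoint rescaled to unit area. For $z\in M$ and $w\in\cN_z$ put
\[
z\oplus w=\bigl(z_1\oplus w_1,\ \exp(X_2)(z_2\oplus w_2),\ \dots,\ \exp(X_\nu)(z_\nu\oplus w_\nu)\bigr).
\]
The action of $G$ is linear in period coordinates. Hence, whenever $z\oplus w$ is defined,
\begin{equation}\label{eq:equiv}
g(z\oplus w)=gz\oplus gw\qquad\text{for all }g\in G.
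\end{equation}

\begin{Lemma}\label{lem:chart}
For every compact set $K\subset M$ there is $\delta_1\in(0,\frac1{10})$ with the following property. For $z\in K$ the map $(g,w)\mapsto g(z\oplus w)$ is defined on $\{|g-I|\le\delta_1,\ \norm w\le\delta_1\}$, and is bi-Lipschitz onto a neighborhood of $z$. In these coordinates $\mu$ is comparable to the product of Haar and Lebesgue measure. All constants, including the size of the neighborhood, are uniform in $z\in K$.
\end{Lemma}

\begin{proof}
The space $E_i^{\rm taut}\otimes\R^2$ is tangent to the $\operatorname{GL}_2^+(\R)$-orbit of $z_i$, and $E_i^\perp\otimes\R^2$ is a complement to it. So the inverse function theorem applies, uniformly on $K$. The measure $\mu$ has a smooth positive density.
\end{proof}

For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ we have
\begin{equation}\label{eq:matrix}
u_{s'}gu_{-s}=\begin{pmatrix}a+s'c&\ b-sa+s'(d-sc)\\ c&d-sc\end{pmatrix}.
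\end{equation}
This matrix is lower triangular when $s'=\phi_g(s):=(as-b)/(d-cs)$. Therefore, if $|g-I|\le\rho$ with $\rho$ small, then for $s\in[0,1]$ and $n\ge0$,
\begin{equation}\label{eq:mobius}
|\phi_g(s)-s|+|\phi_g'(s)-1|+\bigl|a_nu_{\phi_g(s)}gu_{-s}a_{-n}-I\bigr|\le C\rho .
\end{equation}

\subsection{Boxes}
We shall write $R=e^{2n}$, with $n$ real. If $z=a_{-n}x$, then $u_{sR}x=a_nu_sz$. So an orbit segment of length $R$ is the image under $a_n$ of a segment of length one.

\begin{Definition}
For $\eta\in\R$, let $\Bx_n^\eta(z)$ be the set of $w\in\cN_z$ such that, for all $i$,
\[
\norm{\bar w_i}\le e^{-(1+\lambda^{(i)}+\eta)n},\qquad \norm{w_i}\le e^{-(1+\eta)n},\qquad \norm{X_i}\le e^{-(2+\eta)n}.
\]
Here $\bar w_i$ is the image of $w_i$ in $W_i\otimes\R^2$.
\end{Definition}

The spaces $W_i\otimes\R^2$ and $E^0_i\otimes\R^2$ have dimensions $2(2r_i-2)$ and $2k_i$. Thus, uniformly for $z$ in a compact set,
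\begin{equation}\label{eq:volume}
\vol\Bx^\eta_n(z)\asymp\exp\bigl(-n(2\Delta+\eta\dim\cN)\bigr).
\end{equation}

\section{Reduction to a good matching}

A matching function may have jumps. We remove them by discarding a small set of times.

\begin{Lemma}\label{lem:good}
Let $\epsilon\le10^{-3}$, and let $x,x'$ lie in the same Kakutani ball with parameters $(\epsilon,\cP,R)$. There are a set $A\subset[0,R]$ with $|A|\ge0.9R$ and a map $h:A\to[0,R]$ such that
\[
\cP(u_tx)=\cP(u_{h(t)}x')\quad\text{and}\quad|h(t)-h(t')|\le4|t-t'|\qquad(t,t'\in A).
\]
If $x,x'$ lie in the same Hamming ball, we may take $h(t)=t$.
\end{Lemma}

\begin{proof}
The last assertion is clear. In general, compose the matchings of $x$ and $x'$ with the center of the ball. This gives an increasing map $h$ on a set $A_0$, with $|A_0|,|h(A_0)|\ge(1-3\epsilon)R$, which changes the measure of subsets by a factor between $\frac12$ and $2$.

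Let $B$ be the union of the intervals $J\subset[0,R]$ with $|J\setminus h(A_0)|>|J|/2$. The Hardy--Littlewood inequality gives $|B|\le12\epsilon R$. Put $A=A_0\setminus h^{-1}(B)$, so that $|A|\ge(1-27\epsilon)R$. For $t<t'$ in $A$, the interval $J=[h(t),h(t')]$ satisfies
\[
|J|\le2|J\cap h(A_0)|\le4(t'-t).\qedhere
\]
\end{proof}

\section{Main lemma}\label{sec:main}

Fix a compact set $K\subset M$ with $\mu(K)>0.999$. Let $\delta_1$ be given by Lemma~\ref{lem:chart} for the compact set $K^+=\{u_sz:z\in K,\ |s|\le1\}$, and put $\delta=\delta_1/100$.

\begin{Definition}
Let $0<\delta_0<\delta$. A pair $(y,y')$ is \textbf{$\delta_0$-close} if $y\in K$ and $y'=g(y\oplus w)$ with $|g-I|\le\delta_0$ and $\norm w\le\delta_0$. If $c$ is the lower left entry of $g$, the \textbf{depth} of the pair is
\[
\sup\bigl\{j\ge0:\ \max\bigl(e^{2j}|c|,\ \norm{a_{-j}w^-}\bigr)\le\delta\bigr\}\in[0,\infty].
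\]
\end{Definition}

By \eqref{eq:equiv},
\begin{equation}\label{eq:root}
a_{-j}y'=(a_{-j}ga_j)\,(a_{-j}y\oplus a_{-j}w).
\end{equation}
By \ref{N2}, we have $|a_{-j}ga_j-I|\le\delta$ and $\norm{a_{-j}w}\le\delta$ whenever $j\geq 0$ is at most the depth. The following lemma says that in any matching, short stretches of closeness account for only a small part of the time.

\begin{Lemma}[Main Lemma]\label{lem:main}
For every sufficiently small $\eta>0$ there are $\delta_0\in(0,\delta)$ and a set $Y\subset K$ with $\mu(Y)>0.99$ such that the following holds. Let $x,x'\in M$ and $R=e^{2n}$. Let $\cT\subset[0,R]$ be measurable, and let $h:\cT\to\R$ be $4$-Lipschitz. Suppose that for every $t\in\cT$,
\[
u_tx\in Y\quad\text{and}\quad(u_tx,u_{h(t)}x')\text{ is $\delta_0$-close}.
\]
Then the set of $t\in\cT$ for which this pair has depth less than $(1-3\eta)n$ has measure at most $R/10$.
\end{Lemma}

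The gaps needed in the proof come from the fact that most $G$-orbits do not nearly close up. For $T\ge2$ and $\rho>0$, let $\cD(T,\rho)$ be the set of $z\in K$ for which there are points $z',z''$ within distance $\rho$ of $z$ and an element $q\in G$ with
\[
qz'=z'',\qquad 2\le\norm q\le T .
\]

\begin{Lemma}\label{lem:closing}
There is a constant $C_1$ such that $\mu(\cD(T,\rho))\le C_1T^{C_1}\rho^{1/3}$.
\end{Lemma}

We first deduce the Main Lemma.

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Take $\eta$ so small that $8\eta<\kappa/4$ and $9C_1\eta<\kappa/12$. For a large integer $j_0$, let $Y$ be the set of $y\in K$ with the following properties.
\begin{enumerate}[label=(Y\arabic*)]
\item\label{Y1} For every real $N\ge2j_0$ there is an integer $j$ with $j\le N\le(1+\eta)j$ and $a_{-j}y\in K$.
\item\label{Y2} $\norm{a_{-j}w^+}\le e^{-\kappa j}\norm{w^+}$ for all $w\in\cN_y$ and all integers $j\ge j_0$.
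\item\label{Y3} $a_{-j}y\notin\cD(e^{9\eta j},e^{-\kappa j/4})$ for all integers $j\ge j_0$.
\end{enumerate}
Almost every $y\in K$ has these properties for some $j_0$. This follows respectively from the ergodic theorem, from \ref{N3}, and from Lemma~\ref{lem:closing} with the Borel--Cantelli lemma. So $\mu(Y)>0.99$ if $j_0$ is large. We shall ask $j_0$ to exceed a few more constants, which depend only on $K$ and $\eta$. Put $\delta_0=\delta e^{-4j_0}$. By \ref{N2}, every $\delta_0$-close pair has depth at least $2j_0$.

\medskip
\emph{Step 1: sorting the times.}
Suppose that the pair at time $t\in\cT$ has depth $N<(1-3\eta)n$. Assign to $t$ the largest integer $j$ provided by \ref{Y1} for $y=u_tx$. Let $\cT_j$ be the set of times to which $j$ is assigned, so that $j_0\le j<(1-3\eta)n$.

Fix $j$. For $t\in\cT_j$ put $z_t=a_{-j}u_tx\in K$, and write \eqref{eq:root} as
\[
a_{-j}u_{h(t)}x'=g_t(z_t\oplus w_t).
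\]
Let $c_t$ be the lower left entry of $g_t$. Then $|g_t-I|\le\delta$ and $\norm{w_t}\le\delta$. Moreover
\begin{equation}\label{eq:profile}
\norm{w_t^+}\le e^{-\kappa j},\qquad \max\bigl(|c_t|,\norm{w_t^-}\bigr)\ge\delta e^{-2\eta j}.
\end{equation}
The first inequality follows from \ref{Y2}. For the second, the maximum in the definition of depth equals $\delta$ at time $N$, and by \ref{N2} it decreases by a factor of at most $e^{2(N-j)}\le e^{2\eta j}$ as we pass from $N$ to $j$.

Given $t,t'\in\cT_j$, put $s=e^{-2j}(t'-t)$ and $s'=e^{-2j}(h(t')-h(t))$. Then $|s'|\le4|s|$ and $z_{t'}=u_sz_t$. By \eqref{eq:equiv},
\begin{equation}\label{eq:transport}
g_{t'}(z_{t'}\oplus w_{t'})=u_{s'}g_tu_{-s}\,(z_{t'}\oplus u_sw_t).
\end{equation}
If $|s|\le\delta$, both sides are in the range of Lemma~\ref{lem:chart}. Hence
\begin{equation}\label{eq:local}
w_{t'}=u_sw_t\quad\text{and}\quad g_{t'}=u_{s'}g_tu_{-s}\qquad\text{if }|s|\le\delta .
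\end{equation}
We call $t\in\cT_j$ \emph{transversal} if $\norm{w_t}\ge e^{-\kappa j/2}$, and \emph{tangential} otherwise.

\medskip
\emph{Step 2: transversal times.}
Consider an interval of length $\delta e^{2j}$ that contains a transversal time $t$. By \eqref{eq:profile} and \eqref{eq:local}, every $t'\in\cT_j$ in this interval satisfies
\[
\norm{(u_sw_t)^+}\le e^{-\kappa j}\le e^{-\kappa j/2}\norm{w_t}.
\]
By \ref{N4} these $t'$ form a set of measure at most $Ce^{-\kappa j/4}e^{2j}$. We can cover $[0,R]$ by at most $2R/(\delta e^{2j})$ such intervals. So the transversal times in $\cT_j$ have measure at most $Ce^{-\kappa j/4}R$.

\medskip
\emph{Step 3: the gap between tangential times.}
We claim that two tangential times $t<t'$ in $\cT_j$ cannot satisfy
\begin{equation}\label{eq:forbidden}
e^{3\eta j}\le s\le e^{4\eta j}.
\end{equation}
Suppose that they do, and put $q=g_{t'}^{-1}u_{s'}g_tu_{-s}$. By \eqref{eq:transport},
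\[
q\,(z_{t'}\oplus u_sw_t)=z_{t'}\oplus w_{t'} .
\]
By \ref{N1}, both $u_sw_t$ and $w_{t'}$ have norm at most $Ce^{8\eta j-\kappa j/2}$. If $j_0$ is large, the two points $z_{t'}\oplus u_sw_t$ and $z_{t'}\oplus w_{t'}$ are therefore within $e^{-\kappa j/4}$ of $z_{t'}$. Also $\norm q\le Cs^2\le e^{9\eta j}$.

Since $t$ is tangential and $j_0$ is large, \eqref{eq:profile} gives $|c_t|\ge\delta e^{-2\eta j}$. By \eqref{eq:matrix}, the lower right entry of $u_{s'}g_tu_{-s}$ has absolute value at least $\delta e^{\eta j}-2$. Hence $\norm q\ge2$. We have shown that $z_{t'}\in\cD(e^{9\eta j},e^{-\kappa j/4})$. This contradicts \ref{Y3} for $y=u_{t'}x$, and proves the claim.

It follows that the tangential times in any interval of length $e^{(2+4\eta)j}$ form a set of diameter at most $e^{(2+3\eta)j}$. Since $j<(1-3\eta)n$, we have $e^{(2+4\eta)j}\le R$. So the tangential times in $\cT_j$ have measure at most $2e^{-\eta j}R$.

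\medskip
Altogether $\sum_j|\cT_j|\le R\sum_{j\ge j_0}(Ce^{-\kappa j/4}+2e^{-\eta j})$. This is at most $R/10$ if $j_0$ is large.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:closing}]
Projecting to the first factor, we may assume that $M=M_1$. We may also assume that $T\rho$ is small, since otherwise the bound is trivial. It suffices to work in one of finitely many period charts, in which we fix a marking. Thus $H=H^1(S,\Sigma;\R)$ and its integer lattice are fixed, and points of the chart are pairs $(x,y)\in E\times E$. These pairs range over a bounded set, and $x,y$ are uniformly linearly independent because the area is one.

Let $z=(x,y)\in\cD(T,\rho)$, with $z',z'',q$ as in the definition. In our marking, $(q_*)^{-1}$ is an integer matrix $\gamma$ acting on $H$, and $\norm\gamma\le CT$ by \eqref{eq:norm}. It takes the periods of $z''$ to $q$ times the periods of $z'$. Hence
\begin{equation}\label{eq:periods}
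(\gamma x,\gamma y)=q\cdot(x,y)+O(T\rho),
\end{equation}
where the entries of $q\cdot(x,y)$ are linear combinations of $x$ and $y$. In particular the polynomial map
\[
P_\gamma:E\times E\to\textstyle\bigwedge^3H,\qquad P_\gamma(x,y)=x\wedge y\wedge\gamma x,
\]
is $O(T\rho)$ at $z$.

Suppose that $\gamma|_E$ is within a small constant $c_0$ of $\sigma$ times the inclusion $E\to H$, for some $\sigma\in\R$. Then \eqref{eq:periods} gives $q=\sigma I+O(c_0+T\rho)$. As $\det q=1$, this contradicts $\norm q\ge2$. So $\gamma|_E$ is at distance at least $c_0$ from the scalar maps.

The polynomial $P_\gamma$ depends linearly on $\gamma|_E$, and it vanishes identically only if $\gamma|_E$ is scalar. Indeed, in that case $\gamma x\in\operatorname{span}(x,y)$ for all independent $x,y\in E$. Since $\dim E\ge3$, this forces $\gamma x\in\R x$ for every $x\in E$. Consequently some coordinate of $P_\gamma$ is a cubic polynomial with a coefficient bounded away from zero, uniformly in $\gamma$.

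By the Remez inequality in several variables \cite{BG}, such a polynomial is at most $\tau$ in absolute value on a subset of Lebesgue measure $O(\tau^{1/3})$ of any fixed ball. Now $\mu$ is the cone measure of Lebesgue measure, and $P_\gamma$ is homogeneous. So each $\gamma$ accounts for a set of $\mu$-measure $O((T\rho)^{1/3})$. There are $O(T^{(\dim H)^2})$ possible matrices $\gamma$, and the lemma follows.
\end{proof}

\section{Algebraic hull and growth of normal vectors}\label{sec:growth}

The aim of this section is to show that the boxes of \S\ref{sec:prelim} describe, up to a small error in the exponents, the normal vectors that stay short along most of an orbit segment.

\begin{Proposition}\label{prop:box}
Let $\eta,\sigma>0$. For almost every $z\in M$, the following hold for all sufficiently large $n$.
\begin{enumerate}[label=\textup{(B\arabic*)}]
\item\label{B1} For all $s\in[0,1]$ outside a set of measure at most $\sigma$, we have $\norm{a_nu_sw}\le\sigma$ for every $w\in\Bx_n^\eta(z)$.
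\item\label{B2} If $w\in\cN_z$ and $\bigl|\{s\in[0,1]:\norm{a_nu_sw}\le1\}\bigr|\ge\sigma$, then $w\in\Bx_n^{-\eta}(z)$.
\end{enumerate}
\end{Proposition}

The main point is the following lemma, in which the estimate is uniform in the vector.

\begin{Lemma}\label{lem:uniform}
Let $M$ be a single affine invariant submanifold with $r\ge2$. For almost every $z$ and every $\eta>0$,
\[
\lim_{n\to\infty}\ \sup_{\substack{w\in W_z\otimes\R^2\\ \norm w=1}}\bigl|\{s\in[0,1]:\norm{a_nu_sw}\le e^{(1+\lambda-\eta)n}\}\bigr|=0 .
\]
\end{Lemma}

We use the theorem of Eskin, Filip and Wright \cite[Thm.~1.2]{EFW}: the algebraic hull of the Kontsevich--Zorich cocycle on $p(E)$ is the full group of symplectic maps that preserve the tautological plane. This is the group $\Sp(E^{\rm taut})\times\Sp(W)$. The algebraic hull preserves the fibers of every measurable invariant subbundle of a tensor construction on $p(E)$. Now $W\otimes\R^2\cong W\otimes E^{\rm taut}$ is a subbundle of $p(E)\otimes p(E)$, on which this group acts irreducibly. Therefore
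\begin{equation}\label{eq:irred}
\begin{gathered}
\text{$W\otimes\R^2$ has no measurable $G$-invariant subbundles}\\
\text{other than $0$ and itself.}
\end{gathered}
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:uniform}]
Let $B<G$ be the group of lower triangular matrices. Give the circle $B\backslash G$ its rotation invariant probability measure $\ell$. For $\theta=Bg$ put
\[
S_z(\theta)=\Bigl\{w\in W_z\otimes\R^2:\ \limsup_{t\to\infty}\tfrac1t\log\norm{a_tgw}<1+\lambda\Bigr\}.
\]
This is a linear subspace. It does not depend on the representative $g$, because $a_tba_{-t}$ is bounded for $b\in B$ and $t\ge0$. It satisfies $S_{gz}(\theta g^{-1})=gS_z(\theta)$.

The top exponent of $a_t$ on $W\otimes\R^2$ is $1+\lambda$. By the theorems of Oseledets and Fubini, for almost every $z$ and almost every $\theta=Bg$ the subspace $S_z(\theta)$ is proper, and
\begin{equation}\label{eq:oseledets}
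\tfrac1{n_i}\log\norm{a_{n_i}gw_i}\to1+\lambda\quad\text{whenever }n_i\to\infty,\ w_i\to w\notin S_z(\theta).
\end{equation}

For a subspace $F\subset W_z\otimes\R^2$ put $\Theta_z(F)=\{\theta:F\subset S_z(\theta)\}$. We claim that for almost every $z$, we have $\ell(\Theta_z(F))=0$ for \emph{all} $F\ne0$.

The largest dimension of a subspace $F$ with $\ell(\Theta_z(F))>0$ is a measurable $G$-invariant function of $z$. So it is almost surely a constant $d_0$. Suppose that $d_0\ge1$, and call $F$ \emph{maximal} if $\dim F=d_0$ and $\ell(\Theta_z(F))>0$. If $F\ne F'$ are maximal, then $\Theta_z(F)\cap\Theta_z(F')=\Theta_z(F+F')$ is null. Thus there are at most countably many maximal subspaces, and $\sum_F\ell(\Theta_z(F))\le1$.

Consider the set
\[
\{(z,\theta,\theta'):\ \theta,\theta'\in\Theta_z(F)\text{ for some maximal }F\}\subset M\times(B\backslash G)^2 .
\]
It is $G$-invariant and has positive measure. The group $G$ is transitive on pairs of distinct points of the circle, and the stabilizer of one such pair contains the flow $a_t$, which is ergodic on $M$. So $G$ acts ergodically on $M\times(B\backslash G)^2$, and our set is conull. That is, $\sum_F\ell(\Theta_z(F))^2=1$ for almost every $z$.

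Hence there is exactly one maximal subspace $F_z$, and it lies in $S_z(\theta)$ for almost every $\theta$. The spaces $F_z$ form a nonzero, proper, measurable $G$-invariant subbundle. This contradicts \eqref{eq:irred} and proves the claim.

Now let $z$ satisfy the claim and \eqref{eq:oseledets}, and suppose that the conclusion of the lemma fails at $z$. Then there are $n_i\to\infty$ and unit vectors $w_i\to w$ such that the sets
\[
\{s\in[0,1]:\norm{a_{n_i}u_sw_i}\le e^{(1+\lambda-\eta)n_i}\}
\]
have measure bounded away from zero. The map $s\mapsto Bu_s$ is a chart on the circle, so by the claim $w\notin S_z(Bu_s)$ for almost every $s$. By \eqref{eq:oseledets}, the indicator functions of these sets tend to zero almost everywhere. This contradicts the dominated convergence theorem.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:box}]
It suffices to treat the summands of $\cN$ one at a time, with a smaller $\sigma$.

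On a summand $\mathfrak{sl}_2(\R)$ we have
\[
e^{2n}\norm{(u_sX)^+}\le\norm{a_nu_sX}\le Ce^{2n}\norm X .
\]
So \ref{B1} is clear, and \ref{B2} follows from \ref{N4}.

Consider a summand $E^\perp\otimes\R^2$. Let $\Omega_n$ be the set of $s\in[0,1]$ such that $(a_nu_s)_*$ has norm at most $e^{(\lambda+\eta/4)n}$ on $E^\perp_z$, and such that the restrictions of $(a_nu_s)_*$ and of $(a_n)_*$ to $E^0_z$ and $E^0_{u_sz}$ change norms by a factor between $e^{-\eta n/4}$ and $e^{\eta n/4}$. By Oseledets' theorem, $|\Omega_n|\to1$ for almost every $z$. Write a vector $w$ as
\[
w=w'+w'',\qquad \norm{w'}=\norm{\bar w},\quad w''\in E^0\otimes\R^2,\quad\norm{w''}\le2\norm w .
\]
For $s\in\Omega_n$ we then have
\begin{gather}
\norm{a_nu_sw'}\le Ce^{(1+\lambda+\eta/4)n}\norm{\bar w},\label{eq:wprime}\\
e^{(1-\eta/4)n}\norm{(u_sw'')^+}\le\norm{a_nu_sw''}\le Ce^{(1+\eta/4)n}\norm{w''}.\label{eq:wrel}
\end{gather}
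The two upper bounds give \ref{B1}.

Let $w$ satisfy the hypothesis of \ref{B2}, and let $n$ be large. Lemma~\ref{lem:uniform} gives
\[
\norm{\bar w}\le e^{-(1+\lambda-\eta/4)n};
\]
if $r=1$ this is trivial, as $\bar w=0$. By \eqref{eq:wprime}, we have $\norm{a_nu_sw''}\le Ce^{\eta n/2}$ on a subset of $\Omega_n$ of measure at least $\sigma/2$. The lower bound in \eqref{eq:wrel}, together with \ref{N4}, now gives $\norm{w''}\le C\sigma^{-2}e^{-(1-3\eta/4)n}$. Therefore $\norm w\le e^{-(1-\eta)n}$ for large $n$, as required.
\end{proof}

\section{Counting the balls}

We now prove that $\mathsf e=\Delta$ and $\mathsf s=\Delta+3$. As before, $R=e^{2n}$.

\subsection{Upper bounds}
Fix a finite partition $\cP$ and small $\epsilon,\eta>0$. By regularity of $\mu$, there are a compact set $K'$ with $\mu(K')>1-\epsilon^2/100$ and a number $\tau>0$ such that any two points of $K'$ at distance less than $\tau$ lie in the same atom of $\cP$. By Lemma~\ref{lem:chart} we can choose $\sigma\in(0,\epsilon/16)$ such that
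\begin{equation}\label{eq:tau}
d\bigl(y,g(y\oplus w)\bigr)<\tau/2\qquad\text{for }y\in K',\ |g-I|\le\sigma,\ \norm w\le\sigma .
\end{equation}
Let $\rho>0$ be sufficiently small in terms of $\sigma$.

Say that $s\in[0,1]$ is \emph{good for $z$} if $a_nu_sz\in K'$ and $\norm{a_nu_sw}\le\sigma$ for all $w\in\Bx_n^\eta(z)$. Let $Z_n$ be the set of $z\in K'$ for which the good parameters have measure at least $1-\epsilon/8$. By Markov's inequality and \ref{B1}, we have $\mu(Z_n)>1-\epsilon$ for large $n$.

For $z\in Z_n$ put
\[
U(z)=\{g(z\oplus w):\ |g-I|\le\rho,\ w\in\Bx_n^\eta(z)\}.
\]
Choose a maximal set $\mathcal C\subset Z_n$ for which the sets $U(z)$, $z\in\mathcal C$, are disjoint. By Lemma~\ref{lem:chart} and \eqref{eq:volume},
\[
\#\mathcal C\le C\exp\bigl(n(2\Delta+\eta\dim\cN)\bigr).
\]

Let $z'\in Z_n$. By maximality $U(z')$ meets $U(z)$ for some $z\in\mathcal C$. So
\[
z'\oplus w'=g(z\oplus w),
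\]
where $|g-I|\le5\rho$ and $w,w'$ lie in the respective boxes. Let $\phi=\phi_g$, and put $y=a_nu_sz$ and $y'=a_nu_{\phi(s)}z'$. By \eqref{eq:equiv} and \eqref{eq:mobius},
\[
y'\oplus a_nu_{\phi(s)}w'=b\,(y\oplus a_nu_sw),\qquad |b-I|\le C\rho\le\sigma,
\]
where $b=a_nu_{\phi(s)}gu_{-s}a_{-n}$. Suppose that $s$ is good for $z$ and that $\phi(s)$ is good for $z'$. Then $y,y'\in K'$, and $d(y,y')<\tau$ by \eqref{eq:tau}. Thus $\cP(y)=\cP(y')$.

By \eqref{eq:mobius}, the set of such $s$ and its image under $\phi$ both have measure greater than $1-\epsilon$, and $|\phi'-1|<\epsilon$. Hence $h(t)=R\phi(t/R)$ is an $(\epsilon,\cP,R)$-matching of $a_nz$ with $a_nz'$. So $\#\mathcal C$ Kakutani balls cover $a_nZ_n$, and
\[
\limsup_{R\to\infty}\frac{\log N^{\rm Kak}_R(\epsilon,\cP)}{\log R}\le\Delta+\tfrac12\eta\dim\cN .
\]

For Hamming balls, repeat the argument with $\rho e^{-2n}$ in place of $\rho$ in the definition of $U(z)$, and with $\phi(s)=s$. We still have $|a_nu_sgu_{-s}a_{-n}-I|\le C\rho$. The bound on $\#\mathcal C$ is multiplied by $e^{6n}=R^3$. Letting $\eta\to0$ gives the upper bounds $\Delta$ and $\Delta+3$.

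\subsection{Lower bounds}
Let $K,K^+,\delta,\delta_1$ be as in \S\ref{sec:main}. Fix a small $\eta>0$, and let $\delta_0$ and $Y$ be given by the Main Lemma. Let $\cP$ consist of $M\setminus K$ and finitely many subsets of $K$, so small that any two points in one of them form a $\delta_0$-close pair. Let $\epsilon\le10^{-3}$, and put
\[
m=(1-3\eta)n,\qquad L=\lceil\delta^{-1}e^{2(n-m)}\rceil\le Ce^{6\eta n}.
\]
Cover $[0,R]$ by the windows
\[
J_i=[\,i\delta e^{2m},(i+1)\delta e^{2m}\,],\qquad0\le i<L .
\]
Their total length is at most $2R$. Given $x\in M$, put $z_i=u_{i\delta}a_{-m}x$. Call $J_i$ \emph{typical} if $z_i$ satisfies \ref{B2} with $m$ in place of $n$ and with $\sigma=\delta/4$.

Let $X_n$ be the set of $x$ such that at least $0.9L$ windows are typical and
\[
\bigl|\{t\in[0,R]:u_tx\in Y\cap a_mK\}\bigr|\ge0.9R .
\]
By Proposition~\ref{prop:box} and Markov's inequality, $\mu(X_n)>0.8$ for large $n$. We shall bound the measure of every ball that meets $X_n$.

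Fix $x\in X_n$, and let $x'$ lie in the same Kakutani ball. Take $A$ and $h$ from Lemma~\ref{lem:good}, and let
\[
\cT=\{t\in A:u_tx\in Y\cap a_mK\}.
\]
Then $|\cT|\ge0.8R$, and the hypotheses of the Main Lemma hold. So the set $\cT'\subset\cT$ of times with depth at least $m$ has measure at least $0.7R$. The windows that are not typical have total length at most $0.2R$. Hence there is a typical window $J_i$ with
\[
|\cT'\cap J_i|\ge|J_i|/4 .
\]

For $t\in\cT'\cap J_i$ put $s(t)=e^{-2m}t-i\delta\in[0,\delta]$. Then $u_{s(t)}z_i=a_{-m}u_tx\in K$, and in particular $z_i\in K^+$. As in \eqref{eq:root}, write
\[
a_{-m}u_{h(t)}x'=g_t\,(u_{s(t)}z_i\oplus w_t),\qquad|g_t-I|\le\delta,\quad\norm{w_t}\le\delta .
\]
The derivation of \eqref{eq:local} applies at scale $m$ to any two of these times. It shows that there is a single vector $w\in\cN_{z_i}$ with
\[
w_t=u_{s(t)}w\qquad\text{for all }t\in\cT'\cap J_i .
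\]
The vector $a_mw_t$ is the normal coordinate of the close pair $(u_tx,u_{h(t)}x')$, so its norm is at most $\delta_0$. Thus $\norm{a_mu_sw}\le1$ for a set of $s$ of measure at least $\delta/4$. Since $J_i$ is typical,
\[
w\in\Bx_m^{-\eta}(z_i).
\]

Choose one $t\in\cT'\cap J_i$, and write $e^{-2m}h(t)=i'\delta+s'$ with $i'\in\{0,\dots,L\}$ and $0\le s'<\delta$. Then
\begin{equation}\label{eq:location}
u_{i'\delta}\,a_{-m}x'=g\,(z_i\oplus w),\qquad g=u_{-s'}g_tu_{s(t)},\quad|g-I|\le\delta_1 .
\end{equation}
There are at most $(L+1)^2$ pairs $(i,i')$, and $\mu$ is $G$-invariant. By Lemma~\ref{lem:chart} and \eqref{eq:volume}, the points $x'$ that satisfy \eqref{eq:location} with $z_i\in K^+$ and $w\in\Bx_m^{-\eta}(z_i)$ form a set of measure at most
\[
CL^2\exp\bigl(-m(2\Delta-\eta\dim\cN)\bigr)\le CR^{-\Delta+C_2\eta}.
\]
Here $C_2$ depends only on $\Delta$ and $\dim\cN$. Any family of balls that covers measure $1-\epsilon$ must cover at least $0.7$ of the measure of $M$ inside $X_n$. Hence
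\[
\liminf_{R\to\infty}\frac{\log N_R^{\rm Kak}(\epsilon,\cP)}{\log R}\ge\Delta-C_2\eta .
\]

Now suppose that $x'$ lies in the same Hamming ball as $x$, so that $h(t)=t$. Then we can take $i'=i$ and $s'=s(t)$ in \eqref{eq:location}. By \eqref{eq:local}, the resulting matrix $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ does not depend on $t$, and
\[
g_t=u_{s(t)}\,g\,u_{-s(t)}\qquad\text{for all }t\in\cT'\cap J_i .
\]
The matrix $a_mg_ta_{-m}$ is within $\delta_0$ of the identity, so the upper right entry of $g_t$ is at most $e^{-2m}$ in absolute value. By \eqref{eq:matrix}, this means that
\[
|b+s(d-a)-s^2c|\le e^{-2m}
\]
on a subset of $[0,1]$ of measure at least $\delta/4$. Therefore $|b|$, $|c|$ and $|d-a|$ are at most $Ce^{-2m}$. As $\det g=1$ and $a>0$, it follows that $|g-I|\le Ce^{-2m}$.

This multiplies our bound on the measure of the ball by $Ce^{-6m}=CR^{-3+9\eta}$. Thus
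\[
\liminf_{R\to\infty}\frac{\log N_R^{\rm Ham}(\epsilon,\cP)}{\log R}\ge\Delta+3-(C_2+9)\eta .
\]
Letting $\eta\to0$ completes the proof of Theorem~\ref{thm:product}.

\subsection{Proof of Theorem~\ref{thm:main} and its corollaries}
If $M$ is not a closed orbit, Theorem~\ref{thm:main} is the case $\nu=1$ of Theorem~\ref{thm:product}. If $M$ is a closed orbit, then $r=1$, $k=0$ and $\Delta(M)=0$. The upper bounds above did not use the assumption $\dim E_1\geq 3$, so they give $\mathsf e=0$. The flow is then a classical horocycle flow, whose slow entropy is $3$ by \cite{KVW19}.

For Corollary~\ref{cor:earthquake}, Mirzakhani's theorem \cite{Mi} reduces us to the principal stratum of quadratic differentials. The orientation double cover identifies it, up to a null set, with an affine invariant submanifold. Its tangent space $E$ is the anti-invariant cohomology of the cover, of dimension $6g-6$. All zeros of the quadratic differential have odd order, so $p$ is injective on $E$. Thus $r=3g-3$ and $k=0$. The exponents of $a_t$ on $E\otimes\R^2$ are $\pm1\pm\lambda_i$, and the second largest is $1+\lambda_2$.

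Finally, Corollary~\ref{cor:genus2} follows by substituting $(r,k,\lambda)=(2,0,\frac13)$ and $(2,1,\frac12)$ in Theorem~\ref{thm:main}. \qed

\end{document}
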